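\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\HH}{{\mathbb H}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\SS}{{\mathcal S}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\om}{\omega}
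\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\eps}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subset}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hig}{\operatorname{Hig}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Aut}{\operatorname{Aut}}

\title[Schwartz half-densities and Hecke eigenfunctions]
{Schwartz half-densities and Hecke eigenfunctions on stacks of $G$-bundles over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

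\begin{document}

\begin{abstract}
Let $G$ be a split semisimple group over a $p$-adic field. We prove that the Schwartz space of
half-densities on the stack of $G$-bundles on a curve, with or without parabolic structures, embeds
into the $L^2$-space, and that its image is the algebraic span of the Hecke eigenfunctions.
This confirms conjectures of Braverman and Kazhdan. The main step is a regularity theorem:
Hecke eigendistributions on the stack are locally integrable. We also identify the Schwartz space
with the space of distributions whose wave front set lies in the global nilpotent cone.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, $G$ a split connected semisimple group over $K$, and $C$ a
smooth projective geometrically connected curve of genus $g$ over $K$ with distinct marked $K$-points
$p_1,\ldots,p_N$. We assume that $2g-2+N>0$ (the case $N=0$ is allowed), and denote by
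$\BB=\Bun_G(C,p_1,\ldots,p_N)$ the stack of $G$-bundles on $C$ with Borel reductions at the marked points.

The analytic Langlands program attaches two spaces of half-densities to $\BB$. The first is the
Schwartz space $\SS=\SS(\BB(K),|\om|^{1/2})$ of \cite{GK}, \cite{BK2}. It carries commuting Hecke
operators $H_{\la,z}$, where $\la$ is a dominant coweight and $z\neq p_i$ is a closed point of $C$.
We write $\HH$ for the algebra they generate. Since $\SS$ is defined by taking coinvariants, it comes
with no norm, and its elements are not a priori functions. The second is the Hilbert space
$L^2(\BB(K))$ of half-densities on the locus of generic bundles, studied in \cite{EFK1}. Integration
over orbits, if it converges, gives a map $\pi$ from $\SS$ to half-densities on this locus.

Braverman and Kazhdan \cite{BK2} conjectured that $\pi$ takes values in $L^2(\BB(K))$ and that $\SS$
has a basis of Hecke eigenvectors. The full expectation (see the introductions to \cite{KP} and
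\cite{P}) is that $\pi$ identifies $\SS$ with the algebraic span of the square-integrable
eigenfunctions. Our main result is that this holds for every $G$ and every $C$ as above.
We call a dominant coweight {\it big} if its component in each simple factor of $G$ is nonzero.

\bigskip

\noindent
{\bf Theorem A}. {\it (i) The integrals defining $\pi$ converge absolutely almost everywhere, and $\pi$ is an
embedding of $\SS$ into $L^2(\BB(K))$ with dense image.

\noindent
(ii) One has $\SS=\bigoplus_\chi\SS_\chi$, where $\SS_\chi$ is the eigenspace of $\HH$ with character $\chi$.
The spaces $\SS_\chi$ are finite-dimensional and mutually orthogonal.

\noindent
(iii) Each $H_{\la,z}$ extends to a bounded normal operator on $L^2(\BB(K))$, and the joint eigenspaces
of these operators are exactly the $\SS_\chi$. The operators with big $\la$ are compact and have no common kernel.}

\bigskip

In particular, $\BB$ is an $L^2$-stack in the sense of Kazhdan and Polishchuk \cite{KP}, and the compactness
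conjecture of Etingof, Frenkel and Kazhdan \cite{EFK1} holds over $p$-adic fields (with the common kernel
taken over all closed points).

The injectivity of $\pi$ says that generic orbital integrals are weakly dense in the space $\SS^*$ of
distributions on the stack. We deduce it from the local integrability of eigendistributions, which is
part of the following description of $\SS$ inside $\SS^*$.

\bigskip

\noindent
{\bf Theorem B}. {\it For $\xi\in\SS^*$ the following conditions are equivalent:

\noindent
(a) $\xi$ generates a finite-dimensional $\HH$-module;

\noindent
(b) the wave front set of $\xi$ is contained in the global nilpotent cone;

\noindent
(c) there exists $v_0\in\SS$ such that $\xi(v)=\int\pi(v_0)\pi(v)$ for all $v\in\SS$.

\noindent
Such a distribution is locally integrable on the entire stack, and it is locally constant on the
very stable locus.}

\bigskip

The last assertion is an analog of Harish-Chandra's regularity theorem \cite{HC}. The equivalence of (a) and (b) is
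parallel to the characterization of sheaves with nilpotent singular support in \cite{AGKRRV}.

Some parts of Theorem A were known in rank one. For $G=\SL_2$, it is shown in \cite{BKP} that $\pi(v)$ is
well defined and locally constant on the very stable locus. For $G=\PGL_2$ and $g=0$, the compactness of Hecke
operators is proved in \cite{EFK2} (the case $N=4$ goes back to Kontsevich \cite{Ko}), and the square integrability
of $\pi(v)$ is the main result of \cite{KP}. Recently Polishchuk \cite{P} proved compactness for $\PGL_2$ in
every genus and announced the corresponding $L^2$-property. Several of these results cover local fields which we do not treat.
We know of no published proof of the injectivity of $\pi$, or of part (ii), in genus $\ge 2$, even for $\PGL_2$.
We do not address the problem of parametrizing the characters $\chi$.

The proof goes in the opposite direction to that of \cite{KP}: we study the spectrum on $\SS$ first, and
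the Hilbert space appears only at the end. There are four steps.

First, we develop a reduction theory for wave packets on $T^*\BB$ (Sec.\ \ref{red-sec}). A packet with bounded
Hitchin invariants can be moved into one fixed compact set, with control of its $L^r$-norm for large $r$.
Here we use the contraction of very unstable strata, due to Drinfeld and Gaitsgory \cite{DG} and applied to Schwartz
spaces in \cite{BKP}, and an argument near the nilpotent cone modeled on Howe's finiteness theorem \cite{Ho}.
It follows that each Hecke operator is locally finite on $\SS$.

Second, a high power of a Hecke correspondence is dominant. This was used in \cite{EFK2} and \cite{P} to get
compactness on $L^2$. We apply it instead on a smooth chart of the stack, unstable bundles included, and
get compactness on $L^r$. Together with the first step this shows that eigendistributions with a {\it nonzero}
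eigenvalue are locally integrable (Proposition \ref{spectral-prop}).

Third, we exclude the eigenvalue zero (Proposition \ref{unit-prop}). Near a point of $C$, Hecke operators
satisfy the same relations as Hecke operators on the projective line over a finite field, and
there a positivity argument applies.

Finally, the absolute value of an eigendistribution supplies a weight for the Schur test, and the $L^2$-property
follows by the propagation argument of \cite{KP}.

It was conjectured in \cite[Conj.\ B]{KP} that every very good stack is $L^2$, which would give
another route to the $L^2$-property of $\BB$ for $g\ge 2$. In Appendix \ref{counter-sec} we show that this conjecture is false as stated.

\bigskip

\noindent
{\it Conventions}. We denote by $O\sub K$ the ring of integers, by $\varpi$ a uniformizer, and by $q$ the order of the residue field.
We use the maximum norm on $K^d$, and fix a character $\psi$ of $K$ which is trivial on $O$ but not on $\varpi^{-1}O$.
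Manifolds are $K$-analytic. The sum of the positive coroots of $G$ is denoted by $\la_0$.

\section{Charts and wave packets}

\subsection{Charts}\label{chart-sec}

For a point $E=(\EE,b_1,\ldots,b_N)$ of $\BB$, let $\fa_E\sub\ad\EE$ be the sheaf of sections preserving the flags $b_i$.
The tangent complex of $\BB$ at $E$ is $R\Gamma(C,\fa_E)[1]$. Thus, the tangent space is $T_E=H^1(C,\fa_E)$, and
the fiber of the canonical bundle is $\om_E=\det R\Gamma(C,\fa_E)$. Elements of
$T_E^*\sub H^0(C,\ad\EE\ot\om_C(\sum p_i))$ are called {\it Higgs fields}. Homogeneous generators of the ring of invariants of $\fg$, of degrees $d_i$,
give the Hitchin map $h=(h_i)$ with values in a finite-dimensional $K$-vector space, the Hitchin base. On this space we set
$|a|=\max_i\|a_i\|^{1/d_i}$, so that $|h(t\phi)|=|t|\cdot|h(\phi)|$. A Higgs field $\phi$ is {\it nilpotent} if $h(\phi)=0$.

An open substack of finite type in $\BB$ has the form $[Y/\GL_m]$ with $Y$ a smooth variety. By an analytic family $(E_x)$
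on a manifold $X$ we mean a family which is locally induced by an analytic map to such a $Y(K)$.

\begin{definition}
A {\it chart} is a finite disjoint union $X$ of compact open subsets of affine spaces $K^d$, with an analytic family $(E_x)_{x\in X}$ for which
all the Kodaira--Spencer maps $T_xX\to T_{E_x}$ are surjective. It {\it contains} $E$ if $E\simeq E_x$ for some $x\in X$.
\end{definition}

If $X'$ is a chart and $X$ carries any analytic family, then the manifold $X\times_\BB X'$ of isomorphisms $E_x\simeq E_{x'}$ is submersive over $X$,
and its tangent space surjects onto $T_xX\times_{T_{E_x}}T_{x'}X'$. In particular, the set of $x$ such that $X'$ contains $E_x$ is open.

For a chart $X$, let $\SS(X)$ be the space of locally constant sections of $|\om_X|\ot|\om|^{-1/2}$. We fix a positive trivialization of this local system
and regard its sections as functions, with the norms $\|\cdot\|_r$ of $L^r(X)$. An element $f\in\SS(X)$ has a class $[f]\in\SS$: one multiplies $f$
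by a smooth probability measure on $\GL_m(K)$ and pushes forward along the submersion $\GL_m(K)\times X\to Y(K)$.
In these terms the definition of $\SS$ by coinvariants says that $\SS$ is spanned by the classes $[f]$, subject to the relations
$[u_*f]=[f]$, where $u:X'\to X$ is a submersion of charts equipped with an isomorphism of the families.
A distribution $\xi\in\SS^*$ is {\it locally integrable} if on every chart the functional $f\mapsto\xi([f])$ is given by an $L^1$-function.

Fix a dense open substack of finite type $\BB^\circ\sub\BB$ which is a gerbe under the center $Z$ of $G$ over a smooth variety (see Appendix \ref{generic-sec}).
The set $M$ of isomorphism classes in $\BB^\circ(K)$ is a manifold, and $L^2(\BB(K))$ is the space $L^2(M)$ of square-integrable half-densities on $M$.
In a chart $X$, the preimage of $M$ is an open subset of full measure, submersive over $M$. We denote by $\pi f$ the push-forward of $f\in\SS(X)$ to $M$.
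For $f\ge0$ it is a half-density with values in $[0,+\infty]$. The pairing of \cite{KP} is $|Z(K)|\int_M\pi f\cdot\ov{\pi f'}$.
If $\xi$ is locally integrable, then by Fubini's theorem it comes from a measurable half-density on $M$, and
\begin{equation}\label{fubini-eq}
\xi([f])=\int_M\xi\cdot\pi f .
\end{equation}
In this case $|\xi|$ is also a locally integrable distribution.

\subsection{Wave packets}

Let $X$ be a chart. We write points of $T^*X$ as $\zeta=(x,\eta)$, and set $\|\zeta\|=\|\eta\|$ and $\|\Om\|=\max_{\zeta\in\Om}\|\zeta\|$ for compact $\Om\sub T^*X$.
If $\Om$ is compact and open, then for large $m$ both $T^*X$ and $\Om$ are unions of {\it boxes} $B\times B^*$, where $B$ and $B^*$ are cosets of $\varpi^mO^d$.
For $n\ge2m$ we denote by $\SS_n(\Om)\sub\SS(X)$ the span of the {\it wave packets}
$$1_B(x)\,\psi(\varpi^{-n}\lan\eta,x\ran),\qquad B\times\{\eta\}\sub\Om .$$
For a single box this is the space of functions supported in $B$ with frequencies in $\varpi^{-n}B^*$.
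The space $\SS_n(\Om)$ is finite-dimensional, and for $n\gg0$ it does not depend on $m$. The following properties are immediate.
\begin{itemize}
\item $\SS(X)$ is the orthogonal sum of the spaces $\SS_n(B\times B^*)$ over all boxes. The projection onto a summand is
a multiplication by $1_B$ followed by a convolution with a function of $L^1$-norm $1$. Hence, it has norm $\le1$ in every $L^r$.
\item If $\Om$ contains the zero section, then every $f\in\SS(X)$ lies in $\SS_n(\Om)$ for $n\gg0$.
\item Let $e_l$ be the operator of averaging over cosets of $\varpi^lO^d$. If $\Om$ is disjoint from the zero section, then $e_l\SS_n(\Om)=0$ for fixed $l$ and $n\gg0$.
\end{itemize}

The spaces $T^*_{E_x}\sub T_x^*X$ form a closed subset $\Hig_X\sub T^*X$, on which $h$ is continuous.

\begin{definition}
A distribution $\xi\in\SS^*$ has {\it wave front set in the global nilpotent cone} if for every chart $X$ and every compact open $\Om\sub T^*X$
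containing no nilpotent Higgs field, $\xi$ vanishes on $\SS_n(\Om)$ for $n\gg0$.
\end{definition}

This is the notion of wave front set introduced by Heifetz \cite{He}. We need a uniform version of its functoriality.

\begin{lemma}\label{phase-lem}
Let $X$, $X'$ be charts, $W$ a compact manifold with a smooth positive measure, and $\pr:W\to X$ a submersion. Let $u_s:W\to X'$ be submersions depending analytically
on a parameter $s$ in a neighborhood of a compact set $S\sub K^e$. For a locally constant function $a$ on $S\times W$, set
$$T_sf=u_{s*}(a(s,\cdot)\cdot\pr^*f).$$

\noindent
(i) The operators $T_s$ are uniformly bounded in $L^r$ for $1\le r\le\infty$. For $f\in\SS(X)$, the map $s\mapsto T_sf\in\SS(X')$ is locally constant.

\noindent
(ii) For a compact open $\Om\sub T^*X$, let $\Gamma(\Om)$ be the set of points $(u_s(w),\eta')$, where $s\in S$, such that $u_s^*\eta'=\pr^*\eta$ at $w$ for some $(\pr(w),\eta)\in\Om$.
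Then $\Gamma(\Om)$ is compact and $\|\Gamma(\Om)\|\le c\|\Om\|$, with $c$ independent of $\Om$.
If $\Om'\supset\Gamma(\Om)$ is compact and open, then there exists $n_0$ such that $T_s\SS_n(\Om)\sub\SS_n(\Om')$ for all $s\in S$ and $n\ge n_0$.
\end{lemma}

\begin{proof}
Part (i) holds because $\pr$ and $(s,w)\mapsto(s,u_s(w))$ are locally coordinate projections.
The assertions about $\Gamma(\Om)$ follow from the uniform injectivity of the maps $u_s^*$ on covectors.

It remains to show that the image of a packet with frequency $\eta$ from $\Om$ is orthogonal to every packet with frequency $\eta'$ from a box outside $\Om'$.
Their product is the integral over $W$ of $\psi(\varpi^{-n}\Theta(w))$, where $\Theta(w)=\lan\eta,\pr(w)\ran-\lan\eta',u_s(w)\ran$,
against a function which is constant on balls of a fixed radius. Put $b=\max(1,\|\eta'\|)$.
On the support of this function $d\Theta\ne0$. By compactness and the injectivity of $u_s^*$, we get $\|d\Theta\|\ge c_1b$ there.
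On a small ball of radius $\de$, the phase $\Theta$ differs from its affine approximation by at most $c_2b\de^2$. Here $c_1,c_2>0$ do not depend on $s$, $\eta$, $\eta'$.
Choose $\de\in q^{\Z}$ with $q\le q^nc_1b\de<q^2$. Then $\de<q^{2-n}/c_1$, so for $n\ge n_0$ this radius is small and $q^nc_2b\de^2\le1$.
Thus, on each ball of radius $\de$ the integrand is a multiple of a nontrivial character, and the integral vanishes.
\end{proof}

\subsection{Tame operators}

From now on $A$ denotes a compact open subset of the Hitchin base. For a chart $X$, let $T^*_AX\sub T^*X$ be the complement of the set of Higgs fields $\zeta$ with $h(\zeta)\notin A$.
This is an open subset. Its compact open subsets will be called {\it $A$-sets}.

\begin{definition}\label{tame-def}
(i) A linear map $T:\SS(X)\to\SS(X')$ is {\it tame} if it is bounded in $L^r$ for all large finite $r$, and there exists a constant $c$ with the following property.
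For every $A$ and every $A$-set $\Om$ on $X$, there is an $A$-set $\Om'$ on $X'$ such that $\|\Om'\|\le c\|\Om\|$ and $T\SS_n(\Om)\sub\SS_n(\Om')$ for $n\gg0$.

\noindent
(ii) For compact open sets $\Om\sub T^*X$ and $\Om'\sub T^*X'$, we say that $\Om$ {\it reduces to} $\Om'$ if for $n\gg0$ there are linear maps
$\rho_n:\SS_n(\Om)\to\SS_n(\Om')$ with $[\rho_nf]=[f]$, whose $L^r$-norms are bounded independently of $n$ for each large finite $r$.
\end{definition}

Sums and compositions of tame operators are tame, and so is the restriction to a compact open subset. The relation in (ii) is transitive.
It is also local: if every point of $\Om$ has a neighborhood which reduces to $\Om'$, then so does $\Om$, as one sees by projecting onto small boxes.

\begin{lemma}\label{transfer-lem}
Let $X$, $X'$ be charts, and let $\iota:E_x\to E_{x'}$ be an isomorphism.

\noindent
(i) For a small compact open neighborhood $B$ of $x$, there is a tame operator $T:\SS(B)\to\SS(X')$ with $[Tf]=[f]$. For $f\ge0$ one has $Tf\ge0$ and $\pi Tf=\pi f$.

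\noindent
(ii) Suppose that $\iota$ takes $\zeta\in\Hig_X$ to $\zeta'\in\Hig_{X'}$, and let $\Om'$ be a compact open neighborhood of $\zeta'$. Then $\zeta$ has a neighborhood $\Om$
which reduces to $\Om'$, and such that every Higgs bundle in $\Om$ is isomorphic to one in $\Om'$.

\noindent
(iii) Every point of $T^*X\setminus\Hig_X$ has a neighborhood which reduces to the empty set.
\end{lemma}

\begin{proof}
Choose a neighborhood $W\simeq B\times O^k$ of $\iota$ in $X\times_\BB X'$ on which the map to $X$ is the first projection.
Let $u:W\to X'$ be the other map, and set $Tf=u_*(f\ot dw)$, where $dw$ is the probability Haar measure on $O^k$.
By the description of the tangent spaces of $X\times_\BB X'$, the equality $u^*\eta'=\pr^*\eta$ holds exactly when $\eta$ and $\eta'$ are Higgs fields
corresponding to each other. Now apply Lemma \ref{phase-lem}. For (ii), take $W$ and $\Om$ so small that $\Gamma(\Om)\sub\Om'$.
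For (iii), take $X'=X$ and note that $\Gamma(\Om)$ is empty if $\Om$ does not meet $\Hig_X$.
\end{proof}

\section{Reduction theory}\label{red-sec}

\subsection{Bounded families}

Let $E=(\EE,b_i)\in\BB(K)$, and let $\EE_P$ be a reduction of $\EE$ to a standard parabolic subgroup $P=LU$.
Conjugation by a central cocharacter of $L$ with positive weights on $U$ gives a family $(E_t)_{t\in\A^1}$, such that $E_t\simeq E$ for $t\in K^*$
and the underlying bundle of $E_0$ is induced from the $L$-bundle $\EE_P/U$. (The flags extend to $t=0$ by properness.)
Any chart containing $E_0$ contains $E$. A Higgs field $\phi$ with values in the Lie algebra of $U$ extends to a family $\phi_t$ with $\phi_0=0$.

\begin{lemma}\label{bounded-lem}
For every open substack of finite type $\UU\sub\BB$, there is a chart containing all $K$-points of $\UU$.
\end{lemma}

\begin{proof}
Let us apply the above degeneration to the Harder--Narasimhan reductions, which have finitely many types on $\UU$. Since flag varieties are compact, it is enough to show that
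the semistable $L$-bundles of a given degree over $K$ all occur in a family over a compact set. Their stack has a projective good moduli space (see \cite{R}, \cite{AHH}),
whose $K$-points are covered by finitely many compact subsets of affine opens. Over an affine open, the stack is the quotient by $\GL_m$ of a closed subvariety in a representation $V$.
So it suffices to prove the following: on a subset of $V(K)$ where each invariant polynomial is bounded, the function $v\mapsto\inf_{\gamma\in\GL_m(K)}\|\gamma v\|$ is bounded.

Otherwise, there are vectors $v_j$ with bounded invariants, each of minimal norm in its orbit, such that $\|v_j\|\to\infty$. Rescale them to vectors $v'_j$ of norm $1$ and
pass to a subsequence converging to some $v'$. All invariants of positive degree vanish at $v'$. By Kempf's theorem \cite{Ke}, some cocharacter defined over $K$ contracts $v'$ to $0$.
Hence, $\|\gamma v'\|<1$ for some $\gamma\in\GL_m(K)$. Then $\|\gamma v'_j\|<1$ for large $j$, contradicting minimality.
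\end{proof}

\begin{lemma}\label{nilp-lem}
For every chart $X$ there is a chart $X_1$ such that each nilpotent Higgs bundle in $\Hig_X$ is isomorphic to points of $\Hig_{X_1}$ of arbitrarily small norm.
\end{lemma}

\begin{proof}
These Higgs bundles occur among the $K$-points of a family of nilpotent Higgs bundles over a scheme of finite type. At a generic point of this scheme, the Jacobson--Morozov theorem
gives a parabolic reduction such that the Higgs field lies in the nilradical. It is defined at the generic point of the curve, hence on the whole curve, and it spreads out over an open subset of the base.
By noetherian induction, such reductions exist in families over the strata of a finite stratification. Therefore, the corresponding bundles $E_0$ lie in a substack of finite type.
Let $X_1$ be a chart containing all of them. For small $t$, the family $(E_t,\phi_t)$ lifts to a continuous path in $\Hig_{X_1}$, which meets the zero section at $t=0$.
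\end{proof}

\subsection{Very unstable bundles}

Let $\mu$ be the Harder--Narasimhan type of $\EE$ (a dominant rational coweight), and let $\EE_P$ be the canonical reduction.
The {\it type} of $E=(\EE,b_i)$ consists of $\mu$ and the relative positions of the flags $b_i$ with respect to $\EE_P$.
In characteristic zero the Harder--Narasimhan strata are locally closed and isomorphic to open substacks of $\Bun_P$ (see \cite{Be}, \cite{Sch}).
Hence, the bundles of a given type form a smooth locally closed substack of $\BB$, whose tangent space at $E$ is the image of $H^1(\fa_E\cap\ad\EE_P)$.
We order the types by the dominance order on $\mu$, and for equal $\mu$ by the codimension of the stratum. Each type has finitely many predecessors,
and all bundles near $E$ which are not in the stratum of $E$ have a smaller type.

We say that $E$ is {\it deep} if $\lan\alpha,\mu\ran>2g-2+N$ for some simple root $\alpha$.

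\begin{lemma}\label{contr-lem}
Let $E\in\BB(K)$ be deep. Then there exist a chart $X$ containing $E$, a compact open subset $X^\times\sub X$ consisting of bundles of smaller type than $E$,
and a tame operator $R:\SS(X)\to\SS(X^\times)$ with $[Rf]=[f]$.
\end{lemma}

\begin{proof}
{\bf Step 1}. Let $Q=LU\supset P$ be the maximal parabolic subgroup attached to $\alpha$. Let $\nu$ be a central cocharacter of $L$ with positive weights on $U$, and
$\fg=\bigoplus\fg_j$ the corresponding grading. Denote by $\EE_Q$ the induced reduction, and by $\EE_j$ the vector bundle associated with $\EE_Q/U$ and $\fg_j$.
For $j>0$ all the slopes of $\EE_j$ exceed $2g-2+N$, so
$$H^1(\EE_j(-\textstyle\sum p_i))=0,\qquad H^0(\EE_{-j})=0 .$$
Hence, $\EE_Q$ is induced from $L$, and the global sections of the twist of $U$ surject onto the product of its fibers at the $p_i$.
A Borel subgroup shares a maximal torus with $Q$, and the Levi subgroups of $Q$ are conjugate under $U$. So we can choose the reduction to $L$ in such a way that $\nu$ fixes all the flags $b_i$.
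Then $\nu$ acts by automorphisms of $E$, and $\fa_E=\bigoplus\fa_j$ with $\EE_j(-\sum p_i)\sub\fa_j\sub\EE_j$. Thus, $H^1(\fa_j)=H^0(\fa_{-j})=0$ for $j>0$. Set
$$m_0=\sum_{j>0}j\cdot h^0(\fa_j),\qquad m_1=\sum_{j>0}j\cdot h^1(\fa_{-j}).$$
Each flag imposes $\dim\fg_j$ conditions on sections of $\EE_j\oplus\EE_{-j}$, so the Riemann--Roch formula gives
\begin{equation}\label{gamma-eq}
\gamma:=\frac{m_1-m_0}{2}=\frac{2g-2+N}{2}\sum_{j>0}j\dim\fg_j>0 .
\end{equation}

\noindent
{\bf Step 2}. Let $V=T_E$, and let $V_0=H^1(\fa_0)$ be its fixed subspace. Choose a presentation $[Y/\GL_m]$ near $E$ and a point $y\in Y(K)$ over $E$.
Then $\G_m$ acts on $Y$ via $\nu$ and fixes $y$. By Sumihiro's theorem, $y$ has an invariant affine neighborhood, and this neighborhood has an equivariant map to $T_yY$ which is \'etale at $y$.
Let $\Sigma$ be the preimage of an invariant complement to the tangent space of the orbit. Near $y$, the map $\Sigma\to\BB$ is smooth, and the equivariant map $\Sigma\to V$ is \'etale.

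Let $X\sub V$ be a small ball around $0$ with respect to an eigenbasis, identified with a neighborhood of $y$ in $\Sigma(K)$. The element $\si=\nu(\varpi)^{-1}$ acts on $H^1(\fa_{-j})$ by $\varpi^j$.
It defines an open embedding of charts $\si:X\to X$. We set $X^\times=X\setminus\si X$.

The preimage in $\Sigma$ of the stratum of $E$ is smooth at $y$ and $\G_m$-invariant. Its tangent space is contained in $\bigoplus_{j\ge0}H^1(\fa_j)=V_0$, so near $y$ it consists of fixed points.
Since $X^\times$ does not meet $V_0$, all bundles in $X^\times$ have a smaller type than $E$.

We will also need the fact that at $x_0\in X\cap V_0$ the kernel of the Kodaira--Spencer map lies in $V_0$. Indeed, this map is equivariant and surjective, and for $j>0$
the part of weight $-j$ in its target has dimension at least $-\chi(\fa_{-j})=h^1(\fa_{-j})$.

\noindent
{\bf Step 3}. The element $\si$ multiplies volumes in $V$ by $q^{-m_1}$, and it acts on $\om_E=\det H^0(\fa_E)\ot\det H^1(\fa_E)^{-1}$ by a scalar of absolute value $q^{m_0+m_1}$.
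Hence, if $X$ is small, then
\begin{equation}\label{scaling-eq}
\si_*f=q^{m_1-\frac12(m_0+m_1)}f\circ\si^{-1}=q^{\gamma}f\circ\si^{-1}.
\end{equation}
It follows that $[f]=[1_{X^\times}f]+q^{-\gamma}[f\circ\si]$ for every $f\in\SS(X)$. The sequence $f\circ\si^k$ stabilizes, so
$f'=\sum_{k\ge0}q^{-k\gamma}f\circ\si^k$ belongs to $\SS(X)$, and $f=f'-q^{-\gamma}f'\circ\si$. Thus, the operator $Rf:=1_{X^\times}f'$ satisfies $[Rf]=[f]$.
Since $\|f\circ\si^k\|_r\le q^{km_1/r}\|f\|_r$, it is bounded in $L^r$ for $r>m_1/\gamma$.

\noindent
{\bf Step 4}. We identify the diagonal matrix $\si$ with its transpose, and write $\si^\infty$ for the projection onto $V_0$. For an $A$-set $\Om$ on $X$, consider the compact set
$$\Om_\infty=\{(x,\si^k\eta)\ |\ x\in X,\ 0\le k\le\infty,\ (\si^kx,\eta)\in\Om\}.$$
We claim that $\Om_\infty\sub T_A^*X$. It is enough to show that if $(x,\si^k\eta)$ is a Higgs field, then so is $(\si^kx,\eta)$, with the same value of $h$.
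For finite $k$ this holds because $\si$ is an open embedding of charts. For $k=\infty$, put $x_0=\si^\infty x$ and $\eta_0=\si^\infty\eta$.
Since $\si\eta_0=\eta_0$, the points $(\si^kx,\eta_0)$ are Higgs fields with the same value of $h$ as $(x,\eta_0)$, and the same is true of their limit $(x_0,\eta_0)$.
The covectors $\eta$ and $\eta_0$ agree on $V_0$, so $(x_0,\eta)$ is a Higgs field by the end of Step 2. Finally, $h(x_0,\eta)=h(x_0,\si^k\eta)$ for all finite $k$, so $h(x_0,\eta)=h(x_0,\eta_0)$.

Choose an $A$-set $\Om'\supset\Om_\infty$ with $\|\Om'\|\le\|\Om\|$, and divide $\Om$ and $\Om'$ into boxes of the same size.
The composition of the packet $1_B\psi(\varpi^{-n}\lan\eta,x\ran)$ with $\si^k$ is $1_{\si^{-k}B}\,\psi(\varpi^{-n}\lan\si^k\eta,x\ran)$, and $X\cap\si^{-k}B$ is a union of translates of $B$.
Hence, for large $n$ we have $f\circ\si^k\in\SS_n(\Om')$ for all $f\in\SS_n(\Om)$ and all $k$. This shows that $R$ is tame.
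\end{proof}

The bundles which are not deep lie in a substack of finite type. Using Lemma \ref{bounded-lem}, we fix a chart $X_0$ which contains all of them, as well as all points of $M$.

\begin{prop}\label{R-prop}
For every chart $X$ there is a tame operator $R_X:\SS(X)\to\SS(X_0)$ with $[R_Xf]=[f]$. In particular, the map $\SS(X_0)\to\SS$ is surjective.
\end{prop}

\begin{proof}
By compactness, it is enough to construct such an operator on a neighborhood of each point $x\in X$. We use induction on the type of $E_x$.
If $E_x$ is not deep, we apply Lemma \ref{transfer-lem}(i). If it is deep, we pass by Lemma \ref{transfer-lem}(i) to the chart of Lemma \ref{contr-lem},
and then apply $R$ followed by $R_{X^\times}$. The latter operator exists by the induction assumption.
\end{proof}

\subsection{Reduction of wave packets}

\begin{prop}\label{red-prop}
For every $A$ there is an $A$-set $\Om_A$ on $X_0$ such that every $A$-set on every chart reduces to $\Om_A$. If $0\in A$, then $\Om_A$ contains the zero section.
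\end{prop}

\begin{proof}
Let $X_1$ be the chart attached to $X_0$ by Lemma \ref{nilp-lem}, and let $c$ be the constant of Definition \ref{tame-def}(i) for $R_{X_1}$.
Call $\zeta\in\Hig_{X_0}$ {\it movable} if it is isomorphic to a point of $\Hig_{X_1}$ of norm $\le\|\zeta\|/(qc)$. This condition is invariant under scaling.
By Lemma \ref{transfer-lem}(ii), the movable points form an open subset of the compact set $\{\zeta\in\Hig_{X_0}\ |\ \|\zeta\|=1\}$, and this subset contains all the nilpotent points.
Hence, there exists $\de>0$ such that every $\zeta$ with $|h(\zeta)|\le\de\|\zeta\|$ is movable. So there exists $b>0$ such that every $\zeta$ with $h(\zeta)\in A$ and $\|\zeta\|>b$ is movable.
Let $\Om_A$ be an $A$-set containing the compact set
$$\{\zeta\in\Hig_{X_0}\ |\ h(\zeta)\in A,\ \|\zeta\|\le b\}.$$

By Proposition \ref{R-prop}, it suffices to consider an $A$-set $\Om$ on $X_0$. We show by induction on $\|\Om\|$ that each $\zeta\in\Om$ has a neighborhood which reduces to $\Om_A$.
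If $\zeta$ is not a Higgs field, this follows from Lemma \ref{transfer-lem}(iii). If it is a Higgs field of norm $\le b$, then $\zeta\in\Om_A$. In particular, this settles the case $\|\Om\|\le b$.
In the remaining case $\zeta$ is movable. By Lemma \ref{transfer-lem}(ii), a neighborhood of $\zeta$ reduces to an $A$-set on $X_1$ of norm $\le\|\zeta\|/(qc)$.
The operator $R_{X_1}$ reduces the latter to an $A$-set on $X_0$ of norm $\le\|\Om\|/q$, to which the induction assumption applies.
\end{proof}

Let $V_n(A)\sub\SS$ denote the image of $\SS_n(\Om_A)$. This space is finite-dimensional. Set $A_0=\{a\ |\ |a|\le1\}$.
By Proposition \ref{R-prop}, every element of $\SS$ lies in $V_n(A_0)$ for $n\gg0$.

\section{Hecke operators}

\subsection{Hecke operators in charts}\label{Hecke-sec}

Let $z\ne p_i$ be a closed point of $C$, with a fixed generator of $\om_C$ near $z$. For $E\in\BB(K)$, let $\Gr^\la_{E,z}$ be the smooth $K$-variety of modifications $E'$ of $E$ at $z$ of type exactly $\la$,
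and $\ov{\Gr}{}^\la_{E,z}$ its projective closure in the affine Grassmannian. If $\La$ and $\La'$ are the completions of $\fa_E$ and $\fa_{E'}$ at $z$, then
$$\LL:=\om_{E'}\ot\om_E^{-1}=\det(\La'/\La\cap\La')\ot\det(\La/\La\cap\La')^{-1}.$$
The space $\La/\La\cap\La'$ is the tangent space to $\Gr^\la_{E,z}$, and the residue of the Killing form identifies $\La'/\La\cap\La'$ with its dual. This gives the isomorphism of Beilinson and Drinfeld \cite{BD},
\begin{equation}\label{BD-eq}
|\LL|^{1/2}\simeq|\om_{\Gr^\la_{E,z}}| .
\end{equation}
A different generator of $\om_C$ rescales it by $c^{\dim\Gr^\la}$ for some $c>0$. We use two results of Braverman and Kazhdan \cite[Sec.\ 2 and 3]{BK1} (see also \cite[Sec.\ 1.2]{EFK1} and \cite[Sec.\ 1.2]{BK3}).
\begin{itemize}
\item[(H1)] A locally constant section of $|\LL|^{1/2}$ on $\ov{\Gr}{}^\la_{E,z}(K)$ gives via \eqref{BD-eq} an integrable density on $\Gr^\la_{E,z}(K)$.
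\item[(H2)] The variety $\Gr^{\la+\la'}_{E,z}$ is a dense open subset in the variety of pairs of successive modifications of types $\la$ and $\la'$, compatibly with \eqref{BD-eq}.
\end{itemize}
Property (H1) holds because Schubert varieties are Gorenstein with rational singularities. Both properties are geometric, so they are not affected by twisting by $E$ or by restriction of scalars from $K(z)$.

We recall the definition of Hecke operators on $\SS$ (see \cite{BK2}, \cite{BKP2}) in a form that allows $z$ to move.
Let $D_\eps$ be an analytic family of effective divisors in $C\setminus\{p_i\}$, where $\eps$ runs over a ball $\De$ around $0$ (possibly a point). Let $\FF$ be a $G$-bundle on $C$.
Let $S$ be the compact set of $K$-points over $\De$ of a closed subscheme of finite type in the Beilinson--Drinfeld Grassmannian of modifications of $\FF$ along $D_\eps$.
Let $X$ be a chart such that $E_x|_{D_0}\simeq\FF|_{D_0}$ for all $x$. (For a suitable $\FF$ this holds near any given point of a chart.)

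Take a large integer $m$. After subdividing $X$ and shrinking $\De$, the manifold of isomorphisms $E_x|_{mD_\eps}\simeq\FF|_{mD_\eps}$ contains an open subset $\De\times W$, where $W=X\times O^k$.
Each $s\in S$ defines by regluing a new family $E^s$ on $W$. The manifold $W$ is submersive over the stack of bundles with level structure along $mD_\eps$.
The cotangent space of this stack consists of Higgs fields with poles bounded by $mD_\eps$, and it contains both $T_E^*$ and $T^*_{E^s}$. Therefore, $(W,E^s)$ is a chart.
For $f\in\SS(X)$, the class of $f\ot dw$ in this chart is an element
$$\Phi_f(s)\in\SS\ot|\LL_s|^{1/2}.$$
If $z\in D_\eps$ and the fiber of $S$ over $\eps$ contains $\ov{\Gr}{}^\la_{\FF,z}(K)$, then we say that $(\la,z)$ {\it occurs in} $S$. In this case
\begin{equation}\label{Hecke-eq}
H_{\la,z}[f]=\int_{\Gr^\la_{\FF,z}(K)}\Phi_f .
\end{equation}
The integral is invariant under the group which changes the level structure, and this is why it depends only on $[f]$.
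Operators at distinct points commute, and (H2) gives $H_{\la,z}H_{\la',z}=H_{\la+\la',z}$.

\begin{lemma}\label{lift-lem}
(i) The section $\Phi_f$ is locally constant on $S$.

\noindent
(ii) There exist a chart $X'$ and, for all $(\la,z)$ occurring in $S$, tame operators $\wt H_{\la,z}:\SS(X)\to\SS(X')$ which preserve positivity and satisfy $[\wt H_{\la,z}f]=H_{\la,z}[f]$.
The set $\Om'$ and the lower bound for $n$ in Definition \ref{tame-def}(i) can be chosen independently of $(\la,z)$.
\end{lemma}

\begin{proof}
By compactness, there is a chart $X'$ containing all the bundles $E^s_w$. The fiber product $(S\times W)\times_\BB X'$ is smooth over $S\times W$.
So, after a finite subdivision of $S$ and $W$, it contains an open subset $S\times W'$, where $W'=W\times O^{k'}$. The resulting maps $u_s:W'\to X'$ are submersions,
and they are analytic in $s$ with respect to local embeddings of $S$ into affine spaces. Trivializing $|\LL|$ on $S$, we get $\Phi_f(s)=[T_sf]$, where $T_s$ is a finite sum of operators
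as in Lemma \ref{phase-lem} with $a\ge0$. This proves (i). We define $\wt H_{\la,z}f$ as the integral of $T_sf$ against the finite measure provided by (H1).

Suppose that $u_s^*\eta'=\pr^*\eta$. The left-hand side vanishes along $O^{k'}$, so $\eta'$ is a Higgs field on $E^s$.
It also vanishes along $O^k$, which means that $\eta'$, viewed as a Higgs field on $E$, has no poles along $D_\eps$. Then $\eta$ is this Higgs field on $E$, and $h(\eta)=h(\eta')$.
Thus, $\Gamma(\Om)\sub T_A^*X'$ for every $A$-set $\Om$, and (ii) follows from Lemma \ref{phase-lem}.
\end{proof}

\begin{lemma}\label{compact-lem}
Let $X$ be a chart, let $\la$ be big, and fix $z$. There exists $k_0\ge1$ such that for every positive multiple $k$ of $k_0$ the following holds.

\noindent
(i) For each $x\in X$, the morphism $\Gr^{k\la}_{E_x,z}\to\BB$ is smooth on a dense open subset.

\noindent
(ii) The operator $\wt H_{k\la,z}:L^r(X)\to L^r(X')$ is compact for $1\le r<\infty$.
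\end{lemma}

\begin{proof}
(i) We work over $\ov K$. Let $t$ be a coordinate at a point $z_1$ over $z$. Choose $m$ such that $H^1(\fa_E(mz_1))=0$ for all $E$ in $X$, and choose a basis $(e_i)$ of $\fg$ consisting of nilpotent elements.
After trivializing $E$ near $z_1$, the loops $\prod_i\prod_{j=1}^m\exp(a_{ij}t^{-j}e_i)$ define a map from an affine space to the Grassmannian, whose composition with the map to $\BB$ is smooth at $0$.
Since $\la$ is a combination of all the simple coroots with positive coefficients, the image of this map lies in $\ov{\Gr}{}^{k\la}_{E,z}$ for all sufficiently divisible $k$, independently of $E$.
Hence, the irreducible variety $\Gr^{k\la}_{E,z}$ dominates a component of $\BB$, and we can apply generic smoothness.

\noindent
(ii) The operator is a finite sum of operators given by correspondences
$$Y=(S\cap\Gr^{k\la}_{\FF,z}(K))\times W'\to X\times X'$$
with a nonnegative locally constant density. Let $Y'\sub Y$ be the open set where the map to $X\times X'$ is a submersion. By (i), it has full measure in each fiber of $Y\to X$.
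Let $Y_1\sub Y_2\sub\ldots$ be compact open subsets exhausting $Y'$. The part of the operator coming from $Y_j$ has a locally constant kernel, so it has finite rank.
The $L^\infty$-norm of the remaining part is bounded independently of $j$. Its $L^1$-norm is bounded by the maximum over $x\in X$ of the mass of the fiber of $Y\setminus Y_j$.
This mass is continuous in $x$ and decreases to $0$ for each $x$, so it tends to $0$ uniformly by Dini's theorem. By interpolation, the $L^r$-norm of the remaining part tends to $0$.
\end{proof}

\subsection{Nonzero eigenvalues}

\begin{prop}\label{spectral-prop}
Let $H=H_{\la,z}$.

\noindent
(i) For every $A$, the operator $H$ preserves $V_n(A)$ for $n\gg0$. It is locally finite on $\SS$, and its eigenvalues are bounded.

\noindent
(ii) If $\la$ is big, then for every $\de>0$ the sum of the generalized eigenspaces of $H$ in $\SS$ with eigenvalues of absolute value $\ge\de$ is finite-dimensional.

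\noindent
(iii) Let $\la$ be big, and let $\xi\in\SS^*$ satisfy $\xi\circ(H-\beta)^j=0$ for some $\beta\ne0$ and $j\ge1$. Then $\xi$ is locally integrable, and its wave front set is in the global nilpotent cone.
\end{prop}

\begin{proof}
Let $T$ be a polynomial in $H$ without constant term. It is a linear combination of the operators $H_{k\la,z}$.
Composing their lifts with the operators of Proposition \ref{R-prop}, we get a tame operator $\wh T$ on $\SS(X_0)$ with $[\wh Tf]=T[f]$.
It maps $\SS_n(\Om_A)$ to $\SS_n(\Om')$ for some $A$-set $\Om'$. If $0\in A$, we enlarge $\Om'$ so that it contains the zero section. If $0\notin A$, then $\Om'$ is disjoint from the zero section.
Let $\rho_n:\SS_n(\Om')\to\SS_n(\Om_A)$ be given by Proposition \ref{red-prop}. Then for $n\gg0$ the endomorphism $T_n=\rho_n\wh T$ of $\SS_n(\Om_A)$ lifts $T$.
Fix a finite $r$ for which $\wh T$ and the family $(\rho_n)$ are bounded in $L^r$. The norms of the $T_n$ are then bounded, and taking $T=H$ we get (i).

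Now let $\la$ be big, and let $T$ be a polynomial in $H^{k_0}$, where $k_0$ is given by Lemma \ref{compact-lem} for $X_0$.
Then $\wh T$ is compact on $L^r(X_0)$, so the norm of $(1-e_l)\wh T$ tends to $0$ as $l\to\infty$. Given $\de>0$, we can therefore fix $l$ so that for $n\gg0$
\begin{equation}\label{split-eq}
T_n=T'_n+T''_n,\qquad T'_n=\rho_ne_l\wh T,\qquad\|T''_n\|\le\de/4 .
\end{equation}
This makes sense because for $n\gg0$ the finite-dimensional space $e_l\SS(X_0)$ lies in $\SS_n(\Om')$ if $0\in A$, while $e_l\SS_n(\Om')=0$ if $0\notin A$.

\noindent
(ii) Take $A=A_0$ and $T=H^{k_0}$. The rank and the norm of $T'_n$ are bounded independently of $n$. Hence, the holomorphic functions
$$\frac{\det(1-tT_n)}{\det(1-tT''_n)}=\det\bigl(1-t(1-tT''_n)^{-1}T'_n\bigr)$$
are uniformly bounded on the disc $|t|\le2/\de$. They are equal to $1$ at $t=0$, so by Jensen's formula the number of their zeros in $|t|\le1/\de$ is bounded.
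Thus, the number of eigenvalues of $T$ on $V_n(A_0)$ of absolute value $\ge\de$, counted with multiplicity, is bounded independently of $n$. This implies (ii).

\noindent
(iii) Take $T=1-(1-\beta^{-k_0}H^{k_0})^j$, so that $\xi\circ T=\xi$, and take $\de=2$. Let $c_n$ be the norm of $\xi$ on the finite-dimensional normed space $(\SS_n(\Om_A),\|\cdot\|_r)$.
For $f$ in this space, \eqref{split-eq} gives
$$|\xi([f])|\le|\xi([e_l\wh Tf])|+|\xi([T''_nf])|\le(c+c_n/2)\|f\|_r,$$
where $c$ does not depend on $n$, because $e_l$ has finite rank. Hence, $c_n\le2c$.

For $A=A_0$ this shows that $\xi$ is bounded on $\SS(X_0)$ with respect to $\|\cdot\|_r$. By Proposition \ref{R-prop}, the same is true on every chart for a suitable finite $r$.
So on every chart $\xi$ is given by a function in $L^{r/(r-1)}\sub L^1$.

If $0\notin A$, then we can take $c=0$, so $\xi$ vanishes on $V_n(A)$ for $n\gg0$. A compact open set containing no nilpotent Higgs fields is an $A$-set for some $A$ with $0\notin A$.
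So the assertion about the wave front set follows from Proposition \ref{red-prop}.
\end{proof}

\subsection{Hecke operators at nearby points}

Next, we show that the Hecke operators of type $\la_0$ cannot all act nilpotently on a nonzero vector.

\begin{lemma}\label{point-lem}
There is a closed point $z_0\ne p_i$ such that $E|_{z_0}$ is trivial for all $E\in\BB(K)$.
\end{lemma}

\begin{proof}
Take any closed point $z\ne p_i$. The set $H^1(K(z),G)$ is finite, so all its elements become trivial over some finite extension $F$ of $K(z)$.
The class of $E|_y$ in $H^1(F,G)$ is a locally constant function of $E$ and of $y\in C(F)$. Hence, it is trivial for all $E$ in $X_0$ and all $y$ near $z$.
Since $X_0$ contains the dense set $M$, it is trivial for all $E$ and these $y$. The points defined over proper subfields of $F$ containing $K$ are nowhere dense in $C(F)$, so we can choose $y$ with $K(y)=F$.
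\end{proof}

Let $F=K(z_0)$, with ring of integers $O_F$ and residue field $k$. Choose a coordinate $t$ on $C_F$ at the tautological point over $z_0$.
For each $d\ge1$, fix a monic polynomial $P_d\in O_F[y]$ of degree $d$ with irreducible reduction. For small $\eps\in F$, the equation
\begin{equation}\label{divisor-eq}
\eps^dP_d(t/\eps)=0
\end{equation}
defines a divisor on $C_F$ near this point. Its formal neighborhood maps isomorphically onto the formal neighborhoods of its images in $\A^1_F$ and in $C$.
The image in $C$ is $d\cdot z_0$ for $\eps=0$, and for $\eps\ne0$ it is a closed point, which we denote by $z_{d,\eps}$.
By Lemma \ref{point-lem}, the construction of Sec.\ \ref{Hecke-sec} applies to this family of divisors, with $X=X_0$ and $\FF$ trivial.

\begin{prop}\label{unit-prop}
There exists $d_0$ with the following property. For every $v\in\SS$ and all sufficiently small $\eps\ne0$, there are elements $a_d\in\HH$ such that
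$$v=\sum_{d=1}^{d_0}a_dH_{\la_0,z_{d,\eps}}v .$$
\end{prop}

The reduction of Hecke measures modulo the maximal ideal, used in the proof, goes back to \cite{BK1} and \cite{BKP2}.

\begin{proof}
For a monic $P\in O_F[y]$, let $\Gr_P$ be the ind-projective ind-scheme over $O_F$ classifying $G$-bundles on $\P^1$ trivialized outside $P=0$.
A point $s\in\Gr_P(F)=\Gr_P(O_F)$ gives a bundle $\GG_s$ on $\P^1_{O_F}$, framed at $\infty$. The line
$\LL_s=\det R\Gamma(\P^1_F,\ad\GG_s)\ot(\det\fg)^{-1}$ has a natural $O_F$-lattice, which trivializes $|\LL|$.
With this trivialization, \eqref{BD-eq} for the form $dy$ gives finite positive measures: $\mu_\nu$ on the orbit of type $\nu$ in $\Gr_y(O_F)$, for each dominant $\nu$,
and $\mu^{(d)}$ on the orbit of type $\la_0$ in $\Gr_{P_d}(O_F)$.
They are invariant under the $O_F$-points of the jet groups $J_P$, where $J_P$ is the restriction of scalars of $G$ from $O_F[y]/(P^m)$ for large $m$.
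We denote by a bar the push-forward of a measure to $k$-points.

\noindent
{\bf Step 1}. {\it An identity over $k$.} The measure $\ov\mu_\nu$ is an element of the spherical Hecke algebra ${\mathcal H}$ of $G(k((y)))$.
It is supported on the Schubert variety of type $\nu$ and is positive on its open orbit. Hence, these elements form a basis of ${\mathcal H}$.
Convolution commutes with reduction, so (H2) gives $\ov\mu_\nu*\ov\mu_{\nu'}=\ov\mu_{\nu+\nu'}$.

Isomorphism classes of $G$-bundles on $\P^1_k$ are indexed by dominant coweights. The orbit of type $\nu$ produces the bundle of index $\nu$ and otherwise only bundles of smaller index.
So the push-forward from ${\mathcal H}$ to finitely supported measures on $\Bun_G(\P^1)(k)$ is bijective. Let
$$b_d=\sum_\nu c_{d,\nu}\ov\mu_\nu\in{\mathcal H}$$
be the element with the same push-forward as $\ov\mu^{(d)}$. We claim that $b_1,\ldots,b_{d_0}$ generate the unit ideal for some $d_0$.

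Let $\check T$ be the dual torus, and denote Satake transforms by hats. For $\tau$ in a nonempty open subset of $\check T(\R_{>0})$,
the Borel Eisenstein series converges to a positive function on $\Bun_G(\P^1)(k)$. It is a Hecke eigenfunction with Satake parameter $\tau^d$ at points of degree $d$.
Integrating it against the two measures, we get
$$\wh{b_d}(\tau)=\wh{\ov\mu^{(d)}}(\tau^d)$$
for these $\tau$, and hence for all $\tau\in\check T(\C)$. Since $\ov\mu^{(d)}$ is a nonzero nonnegative measure, its Satake transform is a nonzero combination, with nonnegative coefficients,
of the weights $\nu$ of the representation of the dual group with highest weight $\la_0$. By the pigeonhole principle, there exists $d_0$ such that for every $\tau$
one can find $d\le d_0$ with $\operatorname{Re}\nu(\tau)^d>0$ for all these weights. Then $\wh{b_d}(\tau)\ne0$, and the claim follows from the Nullstellensatz.

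\noindent
{\bf Step 2}. {\it Lifting to $O_F$.} Fix $d$. Let $\Psi$ be a locally constant vector-valued function on the $F$-points of the Schubert varieties in $\Gr_{P_d}\sqcup\Gr_y$ which carry $\mu^{(d)}$ and
the $\mu_\nu$ with $c_{d,\nu}\ne0$. Assume that $\Psi(s)$ depends only on the isomorphism class of the framed bundle $\GG_s$ over $O_F$. We claim that
\begin{equation}\label{Psi-eq}
\int\Psi\,d\mu^{(d)}=\sum_\nu c_{d,\nu}\int\Psi\,d\mu_\nu .
\end{equation}
We may replace $\Psi$ by its average $\ov\Psi$ over the kernel $J^1_P$ of $J_P(O_F)\to J_P(k)$, where $P=P_d$ or $P=y$.
For each $s$, the map $j\mapsto\GG_{js}$ from $J_P$ to the stack of framed bundles is smooth. Indeed, changing the gluing at $P=0$ by an element of $\fg[y]$
is the same, up to sign, as changing it at $\infty$, and $\fg[y]=\fg((y^{-1}))/y^{-1}\fg[[y^{-1}]]$ surjects onto $H^1(\P^1,\ad\GG_s(-\infty))$.

Suppose that the framed bundles $\GG_{s_1}$ and $\GG_{s_2}$ become isomorphic over $k$. Then the fiber product of the two smooth maps has a $k$-point over the unit elements.
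The $O_F$-points reducing to it form a polydisc, which maps onto each of the two groups $J_P^1$, preserving normalized Haar measures. Hence, $\ov\Psi(s_1)=\ov\Psi(s_2)$.
So it is enough to compare the push-forwards of the two sides of \eqref{Psi-eq} to framed bundles over $k$. They are invariant under changes of the framing,
and they agree after forgetting the framing, by the definition of $b_d$. This proves \eqref{Psi-eq}.

\noindent
{\bf Step 3}. {\it Passing to $C$.} Let $v=[f]$ with $f\in\SS(X_0)$, and fix $d\le d_0$. Consider the Beilinson--Drinfeld Grassmannian over $O_F[\eps]$ for the divisors \eqref{divisor-eq}
in the projective line with coordinate $t$. For $\eps\in O_F\setminus0$, the substitution $t=\eps y$ identifies the $F$-points of its fibers over $\eps$ and over $0$ with $\Gr_{P_d}(F)$ and $\Gr_y(F)$.
Let ${\mathcal Y}$ be a closed subscheme, projective over $O_F[\eps]$, which contains the Schubert varieties of Step 2 in these fibers. Let $S\sub{\mathcal Y}(O_F)$ be the part over a small ball.
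The projective line with coordinate $t$ over $O_F$ gives a second trivialization of $|\LL|$. By Lemma \ref{lift-lem}(i) and compactness, in this trivialization
$\Phi_f(s)$ depends only on the reduction of $s\in S$ modulo some nonzero ideal $I\sub O_F$.

Let $\eps\in I\setminus0$ be small, and let $\Psi$ be the restriction of $\Phi_f$ to the fibers over $\eps$ and $0$, written in the trivialization coming from the coordinate $y$.
We check that $\Psi$ satisfies the assumption of Step 2. An isomorphism of framed bundles $\GG_{s_1}\simeq\GG_{s_2}$ over $O_F$ is an element
$$\gamma\in G\bigl(O_F[y^{-1},y^d/P_d(y)]\bigr)\quad\text{with}\quad\gamma(\infty)=1,\quad\gamma s_1=s_2 .$$
Substitute $y^{-1}=\eps t^{-1}$. We see that $\gamma$ is regular on the projective line with coordinate $t$ over $O_F$, away from $t=0$ and the divisor \eqref{divisor-eq}, and that $\gamma\equiv1$ modulo $\eps$ there.
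Hence, $s_1\equiv s_2$ modulo $\eps$ in ${\mathcal Y}(O_F)$. Moreover, $\gamma$ is an isomorphism of bundles on both integral models, so the induced map $\LL_{s_1}\to\LL_{s_2}$ respects both lattices.
Therefore, $\Psi(s_1)=\Psi(s_2)$.

By \eqref{Hecke-eq}, we have $\int\Psi\,d\mu_\nu=c^{\dim\Gr^\nu}H_{\nu,z_0}v$, where $c>0$ depends only on $\eps$.
Since $\dim\Gr^\nu$ is additive in $\nu$, the rule $\ov\mu_\nu\mapsto c^{\dim\Gr^\nu}H_{\nu,z_0}$ defines a homomorphism of algebras $\iota_\eps:{\mathcal H}\to\HH$.
Now \eqref{Psi-eq} says that $\iota_\eps(b_d)v$ is a positive multiple of $H_{\la_0,z_{d,\eps}}v$. It remains to apply $\iota_\eps$ to a relation $1=\sum_{d\le d_0}a'_db_d$ from Step 1.
\end{proof}

\begin{prop}\label{separation-prop}
(i) The space $\SS$ is a sum of finite-dimensional $\HH$-submodules.

\noindent
(ii) For every nonzero $v\in\SS$ there is a locally integrable $\xi\in\SS^*$ with $\xi(v)\ne0$.
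\end{prop}

\begin{proof}
Write $v=\sum a_dH_dv$ as in Proposition \ref{unit-prop}. The operators $H_d$ commute and are locally finite, so $v$ is a sum of joint generalized eigenvectors.
The component on which all the $H_d$ are nilpotent satisfies the same identity as $v$, and iterating this identity we see that it is zero.
Each of the other components lies in a generalized eigenspace of some $H_d$ with a nonzero eigenvalue. By Proposition \ref{spectral-prop}(ii), this is a finite-dimensional direct summand of the $\HH$-module $\SS$,
which proves (i). For (ii), choose such a summand in which $v$ has a nonzero component, and let $\xi$ be a linear form on this summand, extended by zero, with $\xi(v)\ne0$.
Then Proposition \ref{spectral-prop}(iii) applies to $\xi$.
\end{proof}

\section{From the Schwartz space to the $L^2$-space}

\subsection{Hecke classes}

By a {\it chain} we mean a finite sequence of successive modifications of type $\la_0$ at $z_0$, defined over $K$. Since $-w_0\la_0=\la_0$, being joined by a chain is an equivalence relation on $\BB(K)$.
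We call its classes {\it Hecke classes}.

Each Hecke class $\CC$ is open, in the sense that its preimage in every chart is open. Indeed, for $E\in\CC$ the varieties $\Gr^{k\la_0}_{E,z_0}$ have Zariski dense sets of $K$-points by Lemma \ref{point-lem}.
So Lemma \ref{compact-lem}(i) and (H2) show that $\CC$ contains a nonempty open set. The stack of chains of a given length is smooth over $\BB$ via both ends, so the saturation of an open set is open.
Consequently, $\SS=\bigoplus_\CC\SS(\CC)$, where $\SS(\CC)$ is spanned by the classes of functions supported on $\CC$.

\begin{lemma}\label{nonzero-lem}
For every Hecke class $\CC$ one has $\SS(\CC)\ne0$.
\end{lemma}

\begin{proof}
We use the classical method of meromorphic continuation. Let $\RR$ be the discrete valuation ring of rational functions in $q^{-\kappa}$ which are regular at $\kappa=1/2$.
Define $\SS_\RR$ in the same way as $\SS$, using $\RR$-valued sections of $|\om_X|\ot|\om|^{-\kappa}$. Then $\SS(\CC)=\SS_\RR(\CC)\ot_\RR\C$.
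The map $\SS_\RR(X_0)\to\SS_\RR$ is surjective, by the same induction as in Proposition \ref{R-prop}. The only change is that $q^\gamma$ in \eqref{scaling-eq} is replaced by $q^{m_1-\kappa(m_0+m_1)}$.
The geometric series in the definition of $R$ is then summed formally, and its denominator is a unit of $\RR$ by \eqref{gamma-eq}.

Let $\theta$ be a rational section of $\om$ which is nonzero on each component; it exists because $\om|_{\BB^\circ}$ descends to a variety. For $\operatorname{Re}\kappa$ near $0$, the integrals $I(f)=\int f\cdot|\theta|^\kappa$
converge and respect the relations in $\SS_\RR$. By resolution of singularities, as in \cite{I}, $I(f)$ is a combination of products of integrals $\int_{\varpi^jO}|x|^{a\kappa+b}dx$ with integers $a$ and $b\ge0$,
and for a fixed chart only finitely many pairs $(a,b)$ occur. Thus, we get an $\RR$-linear map $I:\SS_\RR\to\C(q^{-\kappa})$. Its values have a common denominator, because this is so on $X_0$.
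It is nonzero on $\SS_\RR(\CC)$, as one sees by taking $f\ge0$ and $\kappa=0$. Hence, $\SS_\RR(\CC)$ has a quotient isomorphic to $\RR$, and so $\SS(\CC)\ne0$.
\end{proof}

\subsection{Square integrability}

For a measurable half-density $w\ge0$ on $M$, let ${\mathsf H}_{\la,z}w(E)$ be the integral of $w$ over $\Gr^\la_{E,z}(K)$, defined using \eqref{BD-eq}.
Both projections of the Hecke correspondence are submersions, so this is a half-density with values in $[0,+\infty]$, well defined almost everywhere.
The integral $\int_Mw'\cdot{\mathsf H}_{\la,z}w$ is the integral of $w'(E)w(E')$ over the manifold of modifications $(E,E')$. Here $|\om_E\ot\om_{E'}|^{1/2}$ is identified with densities on this manifold
by means of the duality between the two relative tangent spaces $\La/\La\cap\La'$ and $\La'/\La\cap\La'$. This description is symmetric in $E$ and $E'$. Setting $\la^*=-w_0\la$, we get
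\begin{equation}\label{symm-eq}
\int_Mw'\cdot{\mathsf H}_{\la,z}w=\int_Mw\cdot{\mathsf H}_{\la^*,z}w' .
\end{equation}
On the other hand, for $f\ge0$ the definition of $\wt H_{\la,z}$ and Tonelli's theorem give
\begin{equation}\label{compat-eq}
\int_M\pi(\wt H_{\la,z}f)\cdot w=\int_M\pi f\cdot{\mathsf H}_{\la,z}w,\qquad\text{so that}\qquad\pi(\wt H_{\la,z}f)={\mathsf H}_{\la^*,z}\,\pi f .
\end{equation}

\begin{prop}\label{L2-prop}
For every chart $X$ and every nonnegative $f\in\SS(X)$, one has $\pi f\in L^2(M)$.
\end{prop}

\begin{proof}
Let $H=H_{\la_0,z_0}$ and ${\mathsf H}={\mathsf H}_{\la_0,z_0}$, and fix a Hecke class $\CC$. First, we show that ${\mathsf H}$ is bounded on $L^2(M\cap\CC)$.
By Lemma \ref{nonzero-lem} and Proposition \ref{separation-prop}(ii), there is a locally integrable distribution $\xi$ which is nonzero on a subset of positive measure in $M\cap\CC$.
Let $f_0$ be the constant function $1$ on $X_0$. By \eqref{fubini-eq} and \eqref{compat-eq},
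$$\int_M\pi f_0\cdot{\mathsf H}^k|\xi|=|\xi|(H^k[f_0]).$$
Since $H$ is locally finite, the right-hand side grows at most exponentially in $k$. Also, $\pi f_0>0$ everywhere on $M$. Hence, for large $c$ the series
$$w=\sum_{k\ge0}c^{-k}{\mathsf H}^k|\xi|$$
converges almost everywhere, and ${\mathsf H}w\le cw$.

We claim that $w>0$ almost everywhere on $M\cap\CC$. For $E\in M\cap\CC$, the set where $\xi\ne0$ in $M\cap\CC$ is covered by the ends of chains starting at $E$.
The critical values of the end point map have measure zero. So for some $k$ the chains of length $k$ from $E$ to this set have positive measure, which gives ${\mathsf H}^k|\xi|(E)>0$.
Now \eqref{symm-eq} and the Schur test with the weight $w$ show that the norm of ${\mathsf H}$ on $L^2(M\cap\CC)$ is at most $c$.

We finish as in \cite{KP}. Let $f_1$ be a positive locally constant half-density on a small ball in $M\cap\CC$, extended by zero. Then ${\mathsf H}^kf_1\in L^2(M)$ for all $k$.
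Any $E\in\CC$ is the end of a chain of some length $k$ starting in this ball. A compact neighborhood $X_E$ of this chain in the manifold of all such chains is a chart containing $E$, via the end point map.
The pull-back of $f_1$ defines a strictly positive $f_E\in\SS(X_E)$ with $\pi f_E\le{\mathsf H}^kf_1$. Thus, $\pi f_E\in L^2(M)$.
By Lemma \ref{transfer-lem}(i) and the compactness of $X$, the half-density $\pi f$ is bounded by a finite linear combination of the $\pi f_E$.
\end{proof}

\subsection{The proofs of the main theorems}

\begin{proof}[Proof of Theorem A]
(i) By Proposition \ref{L2-prop}, the map $\pi:\SS\to L^2(M)$ is well defined. Its image contains all locally constant half-densities with compact support on $M$, so it is dense.
If $\pi(v)=0$, then by \eqref{fubini-eq} all locally integrable distributions vanish on $v$. So $v=0$ by Proposition \ref{separation-prop}(ii).

\noindent
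(ii) By (i), the $L^2$-product is positive definite on $\SS$. By \eqref{symm-eq} and \eqref{compat-eq}, the operator $H_{\la^*,z}$ is adjoint to $H_{\la,z}$.
Thus, $\HH$ acts on each finite-dimensional submodule by commuting normal operators, and Proposition \ref{separation-prop}(i) gives the orthogonal decomposition $\SS=\bigoplus\SS_\chi$.
If $\SS_\chi\ne0$, then $\chi(H_{\la_0,z})\ne0$ for some $z$, by Proposition \ref{unit-prop}. Hence, $\SS_\chi$ is finite-dimensional by Proposition \ref{spectral-prop}(ii).

\noindent
(iii) The space $L^2(M)$ is the Hilbert sum of the $\SS_\chi$, and by \eqref{compat-eq} the Hecke operators act on $\SS\sub L^2(M)$ by the integral formulas of \cite{EFK1}.
By Proposition \ref{spectral-prop}, the eigenvalues of $H_{\la,z}$ are bounded, and for big $\la$ they tend to $0$ (counted with multiplicity). Together with the previous paragraph, this gives all the assertions.
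\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem A, each of the conditions (a) and (c) says that $\xi$ vanishes on all but finitely many $\SS_\chi$. Such a distribution is a finite sum of eigendistributions, each of which has a nonzero eigenvalue
for some $H_{\la_0,z}$. By Proposition \ref{spectral-prop}(iii), it is locally integrable and satisfies (b).
On a chart $X$ consisting of very stable bundles, the only nilpotent Higgs fields are zero. Applying (b) to $\Om=\{\zeta\in T^*X\ |\ \|\zeta\|=1\}$, we see that on each small ball $\xi$ has
finitely many nonzero Fourier coefficients. So it is locally constant on $X$.

Conversely, assume (b). Let $A_1=\{a\ |\ q^{-1}<|a|\le1\}$. The set $\Om_{A_0}$ is contained in $\Om_1\cup\varpi\Om_0$ for some $A_1$-set $\Om_1$ and some $A_0$-set $\Om_0$ on $X_0$, where $\varpi$ acts on covectors.
Since $\SS_n(\varpi\Om_0)=\SS_{n-1}(\Om_0)$, Proposition \ref{red-prop} gives
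\begin{equation}\label{annulus-eq}
V_n(A_0)\sub V_n(A_1)+V_{n-1}(A_0)
\end{equation}
for $n\gg0$. Consider the family of operators $H_{\la_0,z_{d,\eps}}$, where $d\le d_0$ and $\eps\ne0$ runs over a small ball.
By the uniformity in Lemma \ref{lift-lem}(ii), the lower bound for $n$ in Proposition \ref{spectral-prop}(i) can be taken the same for the whole family.
So there exists $n_0$ such that for $n>n_0$ the inclusion \eqref{annulus-eq} holds, the space $V_n(A_1)$ is preserved by the family, and $\xi$ vanishes on it.
Then $V=\sum_{n>n_0}V_n(A_1)$ has finite codimension in $\SS$.

Only finitely many systems of eigenvalues of our family occur in $\SS/V$. If $\SS_\chi\not\sub V$, then $\chi$ restricts to one of these systems, and this restriction is nonzero by Proposition \ref{unit-prop}.
By Proposition \ref{spectral-prop}(ii), a nonzero system comes from finitely many $\chi$. Hence, $\xi$ vanishes on all but finitely many $\SS_\chi$.
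\end{proof}

\appendix

\section{Automorphisms of generic bundles}\label{generic-sec}

The existence of $\BB^\circ$ amounts to the equality $\Aut(E)=Z$ for a generic point $E$ of each component of $\BB$. This is stated in \cite[Sec.\ 1.1]{EFK1}, and for $g\ge2$ it follows from \cite[Thm.\ II.6]{F}.
Here is an argument for $g\le1$, in which case $N\ge1$.

We can work over $\ov K$. Since $\Aut(E)/Z$ embeds into the automorphism group of the induced bundle for the adjoint group, we can assume that $G$ is adjoint.
The normalizer of the Iwahori subgroup in the loop group at $p_1$ acts on $\BB$ and permutes its components transitively. So it suffices to consider the component of the trivial bundle.
For $g=0$, the generic bundle in it is trivial, and the stabilizer of two generic flags is a maximal torus $T$. For $g=1$, the generic bundle is induced from a generic $T$-bundle of degree $0$, and its automorphism group is $T$.
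In both cases at least one more flag is available, and a generic flag has trivial stabilizer in $T$.

\section{A very good stack which is not $L^2$}\label{counter-sec}

Let $\G_a$ act on $\A^4$ by
$$t\cdot(x_1,x_2,y_1,y_2)=(x_1,\ x_2,\ y_1+tx_1^2,\ y_2+tx_2^2).$$
The stabilizers are trivial outside the locus $x_1=x_2=0$, which has codimension $2$ and on which they have dimension $1$. Hence, the stack $[\A^4/\G_a]$ is very good.
The action preserves the volume. By \cite[Lem.\ 2.9]{KP}, the square of the $L^2$-norm of the characteristic function of $O^4$ equals
$$\int_K\operatorname{vol}\{x\in O^2\ |\ tx_1^2,\,tx_2^2\in O\}\,dt=\int_{O^2}\|x\|^{-2}dx=\sum_{k\ge0}(1-q^{-2})=+\infty .$$
Thus, this stack is a counterexample to \cite[Conj.\ B]{KP}.

\end{document}
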